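\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\Gd{G^\vee}
\def\g{\mathfrak{g}}
\def\bb{\mathfrak{b}}
\def\n{\mathfrak{n}}
\def\ft{\mathfrak{t}}
\def\Nt{\widetilde{\mathcal{N}}}
\def\gt{\widetilde{\mathfrak{g}}}
\def\OO{\mathcal{O}}
\def\ZZ{\mathcal{Z}}
\def\PP{\mathcal{P}}
\def\TT{\mathcal{T}}
\def\BB{\mathcal{B}}
\def\St{\mathrm{St}}
\def\Fl{\mathrm{Fl}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\Sym{\mathrm{Sym}}
\def\Tor{\mathrm{Tor}}
\def\qed{$\hfill \square$}

\newtheorem*{theo}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On the local cohomology of central sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

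\paragraph{0.1 Introduction.} Let $G$ be a split connected reductive group over
a finite field, with Langlands dual group $\Gd$. Bernstein's presentation
attaches to every irreducible representation $V_\lambda$ of $\Gd$ a central
element $z_\lambda$ of the affine Hecke algebra of $G$. Formulas for
$z_\lambda$ in the Coxeter presentation were found by Haines \cite{H} for
minuscule $\lambda$, and by Schiffmann \cite{S} for general linear groups and
all $\lambda$. Gaitsgory \cite{Ga} realized $z_\lambda$ as the trace of
Frobenius on a perverse sheaf $Z_\lambda$ of nearby cycles on the affine flag
variety. For minuscule $\lambda$, the degeneration involved is the function
field version of the local model of a Shimura variety with Iwahori level.

From this point of view the formula of \cite{S} counts the composition factors
of $Z_\lambda$, a problem taken up for all $G$ by G\"ortz and Haines \cite{GH}.
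About the stalks of $Z_\lambda$, such formulas give only an alternating sum. In
the spherical Hecke algebra this is enough, because the stalks are pure; they
are given by Lusztig's $q$-analogues of weight multiplicities \cite{L}. The
stalks of $Z_\lambda$ are mixed, and the trace of Frobenius does not separate
degrees from weights.

\paragraph{}The subject of this paper is the local cohomology of $Z_\lambda$ at
the most singular point of its support. For every $G$ and every $\lambda$ we
prove that the equivariant local cohomology vanishes in odd degrees, and we
identify it with the multiplicity space of $V_\lambda$ in a Cohen-Macaulay
module on the commuting variety of $\mathrm{Lie}\,\Gd$ (Theorem 2.4). Degree
and weight correspond to the two gradings of the commuting variety. The result
is a closed formula, in terms of a symmetric polynomial $K_\lambda(t_1,t_2)$
which becomes Lusztig's $q$-analogue at $t_2=0$. We obtain the ordinary stalk
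as well when $G$ is simply connected, and when $G=GL(n)$ and the degree of
$\lambda$ is prime to $n$. In the second case its Betti numbers are counted by
rational parking functions (Section 2.5).

The closest earlier computation that we know is due to Galashin and Lam
\cite{GL}. They found the rational $q,t$-Catalan numbers in the cohomology of
an open positroid variety, whose point count is the trace of Frobenius on our
stalk when $G=GL(n)$ and $\lambda$ is minuscule (compare \cite{H},
\cite{HL}).

\paragraph{}The proof has three steps. We first conjugate an element of length
zero, inside the affine braid group, to a product of a Bernstein generator and
a Coxeter element. Elements of this shape are studied in type A by Gorsky and
Negu\c{t} \cite{GN}. Next, Bezrukavnikov's equivalence \cite{B} gives a
spectral sequence which starts from the cohomology of a line bundle on a
derived scheme of commuting triangular pairs. Finally, we show that this
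cohomology is concentrated in degree zero (Theorem 2.3).

\paragraph{}The idea of applying Hodge modules to derived commuting varieties
is Ginzburg's \cite{Gi}, and his method gives Theorem 2.3 for the trivial line
bundle. Ma \cite{Ma} carried it over to cuspidal local systems on
$\mathfrak{sl}_n$. The complex obtained in that way is made of logarithmic
polyvector fields, while ours is made of logarithmic forms, and the vanishing
theorems of Hodge theory give the wrong range for it. We close the gap by a
hard Lefschetz theorem for the symplectic form. Statements of this kind are
studied by Tighe \cite{Ti}, and proved by Xin \cite{X} when local symplectic
resolutions exist. Section 4 proves the case that we need.

\paragraph{0.2 Notations.} The ground field is $\F_q$, and we fix an
isomorphism $\Ql\simeq\C$. Let $\g$ be the Lie algebra of $\Gd$, identified
with its dual by an invariant form. Let $X$ be the weight lattice of $\Gd$, let
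$R\supset R^+\supset\Sigma$ be its roots, positive roots and simple roots, and
let $W$ be the Weyl group. The half sums of positive roots and coroots are
$\rho$ and $\rho^\vee$. The Borel subgroup $B^\vee$, with Lie algebra
$\bb=\ft\oplus\n$, is the one spanned by the \emph{negative} roots. Thus the
line bundle $\OO(\nu)=\Gd\times^{B^\vee}\C_\nu$ on $\BB=\Gd/B^\vee$ has
sections $V_\nu$ for dominant $\nu$. We put $\widehat{W}=X\rtimes W$ and write
$\bar w$ for the image in $W$ of $w\in\widehat W$. Frobenius means geometric
Frobenius, and eigenspace means generalized eigenspace.

\section{Central sheaves and the Steinberg variety}

\paragraph{1.1} Let $I$ be an Iwahori subgroup of the loop group of $G$, with
pro-unipotent radical $I^0$ and maximal torus $T$, and let $\Fl$ be the affine
flag variety. Let $D$ and $D'$ be the $I$-equivariant and the
$I^0$-equivariant derived categories of $\Ql$-sheaves on $\Fl$ over
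$\overline{\F}_q$. Convolution makes $D$ a monoidal category and $D'$ a right
module over it. For $w\in\widehat W$ let $j_{w*}$ and $j_{w!}$ be the two
perverse extensions of the constant sheaf from the Schubert cell of $w$. If
$l(w)=0$ both are the skyscraper sheaf $\delta_w$.

Let $\mathrm{Br}$ be the braid group of $\widehat W$, with generators $T_w$.
Let $\theta_\nu\in\mathrm{Br}$, $\nu\in X$, be the Bernstein elements,
normalized by $\theta_\nu=T_{t_\nu}$ for dominant $\nu$. The rule
$T_w\mapsto j_{w*}$ is a homomorphism from $\mathrm{Br}$ to the group of
isomorphism classes of invertible objects of $D$. It takes $\theta_\nu$ to the
Wakimoto sheaf $J_\nu$ (see \cite{AB}). The forgetful functor $D\to D'$
intertwines left convolution by $j_{w*}$ with an autoequivalence of $D'$,
namely convolution by the free-monodromic costandard object (\cite{B},
Section 3).

\paragraph{1.2} Fix a dominant $\lambda\in X$ and put
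$d=\langle\lambda,2\rho^\vee\rangle$. Let $IC_\lambda$ be the intersection
complex of the $d$-dimensional Schubert variety attached to $\lambda$ in the
affine Grassmannian, equal to $\Ql[d]$ on the open orbit. Its nearby cycles
$Z_\lambda$ form a perverse sheaf in $D$ which commutes with every object of
$D$, see \cite{Ga}. Inertia acts unipotently, so the eigenvalues of Frobenius
do not depend on the choice of a lift. The Verdier dual of $Z_\lambda$ is
$Z_\lambda(d)$, and its trace function is $(-1)^dq^{d/2}z_\lambda$. We write
$R^k\Psi_\lambda=\mathcal{H}^{k-d}(Z_\lambda)$.

The support of $Z_\lambda$ contains a single closed $I$-orbit. It is the point
$\tau$, where $\tau\in\widehat W$ is the element of length zero congruent to
$t_\lambda$ modulo the affine Weyl group. Let $i$ be the inclusion of this
point. By duality,
\begin{equation}\label{E:dual}
H^n_I(i^!Z_\lambda)=\Hom_D(Z_\lambda,\delta_\tau[n])(-d),
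\end{equation}
\begin{equation}\label{E:dual2}
H^n(i^!Z_\lambda)=\Hom_{D'}(Z_\lambda,\delta_\tau[n])(-d)
=(R^{d-n}\Psi_\lambda)_\tau^*(-d).
\end{equation}

\begin{lem} The eigenvalues of Frobenius on
$H^0_I(i^!Z_\lambda)=H^0(i^!Z_\lambda)$ are of the form $q^e$ with $e\geq 0$,
and $e=0$ occurs.
\end{lem}
\noindent
\textit{Proof.} The two spaces agree because $Z_\lambda$ and $\delta_\tau$ are
perverse. The composition factors of $Z_\lambda$ supported at $\tau$ are of the
form $\delta_\tau(-e)$ with $0\leq e\leq d$, by \cite{GH}, Corollary 1.2. By
\cite{AB}, $Z_\lambda$ surjects onto $j_{t_\lambda*}$, which has a unique
composition factor supported at $\tau$, and this factor is a quotient. It is
$\delta_\tau(-d)$, as one sees by applying the sign character of the Hecke
algebra to the class of $j_{t_\lambda*}$.\qed

\paragraph{1.3} Let $\pi:\Nt=\Gd\times^{B^\vee}\n\to\g$ be the Springer map,
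and let $\gt=\Gd\times^{B^\vee}\bb$. Form the derived fiber products
$$\St=\Nt\times_\g\Nt,\qquad \St'=\gt\times_\g\Nt.$$
Thus $\St$ is the derived fiber at $0$ of the map $\St'\to\gt\to\ft$. We view
$\St$ and $\St'$ as derived schemes over $\Nt$ by the second projection. Both
are pointed by the diagonal $\Delta\simeq\Nt$.

For $\alpha\in\Sigma$, the component of $x\in\n$ in $\g_{-\alpha}$ defines a
section $x_\alpha$ of $\OO(-\alpha)$ on $\Nt$. Let $D_\alpha$ be its zero
divisor. Let $Y_\alpha\subset\BB\times\Nt$ be the $\mathbb{P}^1$-bundle over
$\Nt$ on which the two Borel subalgebras lie in one minimal parabolic
subalgebra of type $\alpha$. Let $\ZZ_\alpha\subset Y_\alpha$ be the sum of the
diagonal divisor and the divisor $x_\alpha=0$. It is a closed subscheme of the
classical truncation of $\St$.

\paragraph{1.4} We use the following form of Bezrukavnikov's theorem
(\cite{B}, Theorem 1, Proposition 53 and Example 57; see also \cite{BCHN},
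Section 2).

\begin{theo}[\cite{B}] There is a monoidal equivalence
$\Phi:D\to D^b\mathrm{Coh}^{\Gd}(\St)$ and an equivalence of module categories
$\Phi':D'\to D^b\mathrm{Coh}^{\Gd}(\St')$ with the following properties.
\begin{enumerate}
\item[i)] The forgetful functor corresponds to direct image along
$\St\to\St'$.
\item[ii)] $\Phi(Z_\lambda)=V_\lambda\otimes\OO_\Delta$,
$\Phi(J_\nu)=\OO_\Delta(\nu)$ and $\Phi(j_{s_\alpha*})=\OO_{\ZZ_\alpha}$.
\item[iii)] Pullback by Frobenius corresponds to pullback by the dilation of
$\g$ of ratio $q^{\pm1}$.
\end{enumerate}
\end{theo}

The sign in iii) is a matter of convention and will be recovered in Section
5.4. The kernel $\OO_{\ZZ_\alpha}$ and its inverse are those of the braid group
action of \cite{BR}. That $\OO_{\ZZ_\alpha}$ goes with $j_{s_\alpha*}$ and not
with $j_{s_\alpha!}$ is forced, since it surjects onto $\OO_\Delta$ while
$\Hom(j_{s_\alpha!},\delta_1)=0$.

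\section{The main result}

\paragraph{2.1} Write $\lambda=\sum_{\alpha\in\Sigma}c_\alpha\alpha+\lambda_0$,
where $\lambda_0\in X\otimes\mathbb{Q}$ is $W$-invariant. The rational numbers
$c_\alpha$ are nonnegative. Let $a_\alpha\in[0,1)$ be their fractional parts,
and set
$$J=\{\alpha\in\Sigma\;|\;a_\alpha\neq0\},\qquad
\mu=\lambda-\sum_\alpha\lfloor c_\alpha\rfloor\alpha
=\lambda_0+\sum_{\alpha\in J}a_\alpha\alpha,$$
$$h=\sum_\alpha\lfloor c_\alpha\rfloor,\qquad r=\dim\ft-|J|.$$
The set $J$ and the weight $\mu\in X$ depend only on $\tau$. Define a partition
function $P_J$, with values in $\Z[t_1,t_2]$, by
$$\sum_\nu P_J(\nu)e^\nu=
\frac{\prod_{\alpha\in R^+\setminus J}(1-t_1t_2e^\alpha)}
{\prod_{\alpha\in R^+}(1-t_1e^\alpha)(1-t_2e^\alpha)},$$
and put
\begin{equation}\label{E:K}
K_\lambda(t_1,t_2)=\sum_{w\in W}(-1)^{l(w)}
P_J\big(w(\lambda+\rho)-\rho-\mu\big).
\end{equation}
This polynomial is symmetric in $t_1,t_2$. Its value $K_\lambda(t_1,0)$ is
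Lusztig's alternating sum for the weight $\mu$ of $V_\lambda$. It is monic of
degree $h$, the leading term coming from $w=1$ and from the partition of
$\lambda-\mu$ into simple roots.

\paragraph{2.2} Consider the $B^\vee$-modules
$$\n_J=\bigoplus_{\alpha\in R^+\setminus J}\g_{-\alpha},\qquad
\bb_J=\Big(\bigcap_{\alpha\in J}\mathrm{Ker}\,\alpha\Big)\oplus\n.$$
We have $[\n,\bb_J]\subset\n_J$. Let
$\C[\n\times\bb_J]\otimes\Lambda\n_J^*$ be the Koszul complex of the map
$$\n\times\bb_J\to\n_J,\qquad (x,y)\mapsto[x,y],$$
with $\Lambda^p\n_J^*$ in cohomological degree $-p$. It is bigraded, with
$\n^*$, $\bb_J^*$ and $\n_J^*$ in bidegrees $(1,0)$, $(0,1)$ and $(1,1)$. Set
$$\mathbf{R}_\tau=R\mathrm{Ind}_{B^\vee}^{\Gd}
\big(\C[\n\times\bb_J]\otimes\Lambda\n_J^*\otimes\C_\mu\big).$$
This is a complex of bigraded $\Gd$-equivariant modules over $\C[\g\times\g]$.
The ring $\C[\ft]$ also acts, through the class of $y$ modulo $\n$.

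\paragraph{2.3} The next statement is proved in Section 4.

\begin{theo} The complex $\mathbf{R}_\tau$ has cohomology only in degree zero.
This cohomology is a Cohen-Macaulay $\C[\g\times\g]$-module of dimension
$\dim\g$, supported on the commuting pairs $(x,y)$ with $x$ nilpotent.
\end{theo}

Put $M_\lambda=\Hom_{\Gd}(V_\lambda,H^0\mathbf{R}_\tau)$. The theorem and the
Weyl-Bott formula give
\begin{equation}\label{E:hilb}
\sum_{a,b}\dim(M_\lambda)_{a,b}\,t_1^at_2^b
=\frac{K_\lambda(t_1,t_2)}{(1-t_2)^r}.
\end{equation}

\paragraph{2.4} We can now describe the local cohomology of $Z_\lambda$. The
proof occupies Section 5.

\begin{theo} Let $G$ be any split connected reductive group and let $\lambda$
be any dominant coweight of $G$.
\begin{enumerate}
\item[i)] We have $H^n_I(i^!Z_\lambda)=0$ for odd $n$. The eigenvalues of
Frobenius on $H^{2b}_I(i^!Z_\lambda)$ are powers of $q$, and the eigenspace for
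$q^{h+b-a}$ is isomorphic to $(M_\lambda)_{a,b}$. Hence
$$\sum_{a,b}\dim H^{2b}_I(i^!Z_\lambda)_{q^{h+b-a}}\;t_1^at_2^b
=\frac{K_\lambda(t_1,t_2)}{(1-t_2)^r}.$$
\item[ii)] There is a spectral sequence from $\Tor^{\C[\ft]}(M_\lambda,\C)$ to
$H^*(i^!Z_\lambda)$, in which the part of $\Tor_p$ of bidegree $(a,b)$
contributes to the degree $2b-p$ and to the eigenvalue $q^{h+b-a}$. It
degenerates if $J=\emptyset$ or $J=\Sigma$.
\end{enumerate}
\end{theo}

\paragraph{Remarks.} i) If $G$ is semisimple and simply connected then
$J=\emptyset$ for all $\lambda$. By (\ref{E:dual2}), the stalk of $Z_\lambda$
at the base point is then dual to the Koszul homology of $M_\lambda$.\\
ii) Taking Euler characteristics, the coefficient of $T_\tau$ in $z_\lambda$ is
$$(-1)^dq^{d/2-h}(1-q^{-1})^{|J|}K_\lambda(q,q^{-1}).$$
iii) We do not prove that the spectral sequence degenerates for the remaining
sets $J$. Nor do we treat the other points of the support, or mixed
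characteristic.

\paragraph{2.5} Let $G=GL(n)$ and suppose that $m=\lambda_1+\cdots+\lambda_n$
is prime to $n$. Then $a_{\alpha_k}$ is the fractional part of $-km/n$. So
$J=\Sigma$, $d=2h+n-1$, and
$\mu_k=\lceil km/n\rceil-\lceil(k-1)m/n\rceil$.

\begin{cor} In this case $K_\lambda$ has nonnegative coefficients, and
$$\sum_{k,e}\dim\big((R^k\Psi_\lambda)_\tau\big)_{q^e}\;u^kv^e
=(1+uv)^{n-1}(u^2v)^h\,K_\lambda(v,u^{-2}v^{-1}).$$
\end{cor}

Let $\lambda$ run through the partitions of $m$ with at most $n$ parts. By
(\ref{E:K}) and \cite{BHMPS}, Corollary 3.7.2, $K_\lambda$ is the coefficient
of the Schur function $s_{\lambda'}$ in the image of $1$ under the Negu\c{t}
element $D_\mu$ of the elliptic Hall algebra. The rational shuffle theorem
(\cite{Me}, \cite{BHMPS}) writes this symmetric function as a sum over rational
parking functions, weighted by the statistics area and dinv. These two
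statistics therefore determine the degrees and the weights of the nearby
cycles.

\paragraph{}\textit{Examples.} i) For $GL(n)$ and $\lambda=(1,0,\ldots,0)$ we
have $h=0$ and $K_\lambda=1$. The corollary gives $(1+uv)^{n-1}$, the known
answer at a point where $n$ components of a semistable model meet.\\
ii) For $GL(5)$ and $\lambda=(1,1,0,0,0)$ we have $h=1$ and
$K_\lambda=t_1+t_2$, which gives $(1+uv)^4(1+u^2v^2)$. This is the mixed Hodge
polynomial of the open positroid variety in $\mathrm{Gr}(2,5)$, see
\cite{GL}.\\
iii) In the Siegel case, where $G=GSp(2g)$ and $\lambda$ is minuscule, $J$
consists of the simple roots of odd index in type $B_g$. We find
$K_\lambda=t_1+t_2-t_1t_2$ for $g=2$, and
$K_\lambda=t_1^2+t_1t_2+t_2^2-t_1t_2(t_1+t_2)$ for $g=3$.

\section{Elements of length zero in the braid group}

\paragraph{3.1} Let $\widehat W$ act on the real span $\mathcal{V}$ of $R$, a
weight acting through its projection to $\mathcal{V}$. Let $A_0$ be the alcove
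defined by $0<\langle\,\cdot\,,\alpha^\vee\rangle<1$ for $\alpha\in R^+$. Let
$C$ be a Weyl chamber. Write $w\in\widehat W$ as a product
$r_1\cdots r_l\,\omega$ of simple affine reflections and an element of length
zero, and put
$$\Theta_C(w)=T_{r_1}^{\epsilon_1}\cdots T_{r_l}^{\epsilon_l}T_\omega.$$
Here $\epsilon_j=1$ if the $j$th step of the gallery
$A_0,\,r_1A_0,\,r_1r_2A_0,\ldots$ crosses its wall in the direction of $C$, and
$\epsilon_j=-1$ otherwise. The element $\Theta_C(w)\in\mathrm{Br}$ does not
depend on the word (see \cite{Go}). Indeed, it is represented by a path with
imaginary part in $C$, and the convex set $\mathcal{V}+\sqrt{-1}\,C$ meets no
complexified wall. From the definition,
\begin{equation}\label{E:cocycle}
\Theta_C(xy)=\Theta_C(x)\,\Theta_{\bar x^{-1}C}(y).
\end{equation}
If $C$ is the dominant chamber then $\Theta_C(t_\nu)=\theta_\nu$ for
$\nu\in X$, and $\Theta_C(w)=T_{w^{-1}}^{-1}$ for $w\in W$.

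\paragraph{3.2} Number the elements of $J$ as $\alpha_1,\ldots,\alpha_k$ in any
order, and let $s_1,\ldots,s_k$ be the corresponding reflections.

\begin{prop} The elements $T_\tau$ and
$\theta_\mu T_{s_1}^{-1}\cdots T_{s_k}^{-1}$ are conjugate in $\mathrm{Br}$.
\end{prop}
\noindent
\textit{Proof.} Put $c=s_1\cdots s_k$ and $w=t_\mu c$. The positive roots sent
by $c$ to negative roots are the $\beta_j=s_k\cdots s_{j+1}\alpha_j$. Applying
the reflections one at a time, we get
$$cp=p-\sum_j\langle p,\beta_j^\vee\rangle\alpha_j\qquad
\text{for }p\in\mathcal{V}.$$
So the fixed locus of $w$ is the affine subspace
$$F=\{p\;|\;\langle p,\beta_j^\vee\rangle=a_{\alpha_j}\text{ for all }j\}.$$
It is nonempty, because the $\beta_j^\vee$ form a basis of the span of the
$\alpha_j^\vee$.

We claim that no wall contains $F$. If a root $\gamma$ lies outside the span of
$J$, then $\gamma^\vee$ is not constant on $F$. If $\gamma$ lies in the span of
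$J$, its $c$-orbit has sum zero, since $c$ fixes no nonzero vector of this
span. The orbit thus contains a positive root followed by a negative one, that
is, it contains some $\beta_j$. For $p\in F$, the relation $p=cp+\mu$ shows
that $\langle p,\gamma^\vee\rangle$ is constant modulo $\Z$ along the orbit.
Hence $\langle p,\gamma^\vee\rangle\equiv a_{\alpha_j}$ is not an integer. This
proves the claim.

A general point of $F$ therefore lies in an alcove $xA_0$, with $x$ in the
affine Weyl group. Then $x^{-1}wx$ preserves $A_0$, and so $wx=x\tau$. Let $C$
be the dominant chamber. By (\ref{E:cocycle}),
$$\Theta_C(w)\,\Theta_{c^{-1}C}(x)=\Theta_C(x)\,T_\tau.$$
The chambers $C$ and $c^{-1}C$ give the same orientation to all walls except
those of directions $\beta_1,\ldots,\beta_k$. None of these separates $A_0$
from $xA_0$, because $0<a_{\alpha_j}<1$. Using a reduced word for $x$ we get
$\Theta_{c^{-1}C}(x)=\Theta_C(x)$. Since
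$\Theta_C(w)=\theta_\mu T_{s_1}^{-1}\cdots T_{s_k}^{-1}$, the proposition
follows.\qed

\paragraph{Remark.} Taking $-A_0$ as the base alcove amounts to applying the
anti-automorphism of $\mathrm{Br}$ which fixes the $\theta_\nu$ and the
$T_{s_\alpha}$. Since the order on $J$ is arbitrary, the proposition holds with
either convention.

\section{Logarithmic forms on the Springer resolution}

\paragraph{4.0 Notations.} Put $\dim\Nt=2N$, and let $\sigma$ be the symplectic
form of $\Nt=T^*\BB$. The divisor $D_J=\sum_{\alpha\in J}D_\alpha$ has simple
normal crossings. Set $L=\OO(\mu)$ and $L'=L^{-1}(-D_J)$. Since
$\OO(D_\alpha)=\OO(-\alpha)$, for sufficiently divisible $n$ we have
\begin{equation}\label{E:root}
L^{-n}\simeq\OO\Big(\sum_{\alpha\in J}na_\alpha D_\alpha\Big).
\end{equation}
The same holds for $L'$ with $1-a_\alpha$ in place of $a_\alpha$, and all that
is proved below for $L$ applies equally to $L'$. We abbreviate
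$\Omega^p_L=\Omega^p_{\Nt}(\log D_J)\otimes L$. A $B^\vee$-module and the
associated vector bundle on $\Nt$ are denoted by the same letter.

\paragraph{4.1} Let $\PP=[\n_J^*\to\bb_J^*]$ be the complex on $\Nt$, in
degrees $-1$ and $0$, whose differential is the transpose of $\mathrm{ad}\,x$.
By definition $\mathbf{R}_\tau=R\Gamma(\Nt,\Sym\,\PP\otimes L)$, and
$\Sym^b\PP$ gives the part of second degree $b$. The vector fields defined by
$\g$ are tangent to $D_J$, so there is a map $\g\to T_{\Nt}(-\log D_J)$.

\begin{lem} The complex $\PP$ is quasi-isomorphic to
$[\Omega^1_{\Nt}(\log D_J)\to\g^*]$.
\end{lem}
\noindent
\textit{Proof.} The tangent bundle of $\Nt$ is the quotient of $\g\oplus\n$ by
$\bb$, embedded by $\xi\mapsto(\xi,-[\xi,x])$. The image of $\g\oplus\n_J$ lies
in $T_{\Nt}(-\log D_J)$ and surjects onto the pullback of $T_\BB$. It contains
$\n_J$ and the vertical fields $[\xi,x]$, $\xi\in\ft$. Modulo $\n_J$ these span
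the fields $x_\alpha\partial/\partial x_\alpha$, $\alpha\in J$. So the image is
all of $T_{\Nt}(-\log D_J)$. The kernel contains the subbundle $\bb_J$ and has
the same rank. This gives an exact sequence
$$0\to\bb_J\to\g\oplus\n_J\to T_{\Nt}(-\log D_J)\to0,$$
whose dual is the assertion.\qed

\paragraph{}Thus $\mathbf{R}_\tau$ is the complex of derived sections, on
$\Nt\times\g$, of the Koszul complex
\begin{equation}\label{E:koszul}
\Omega^{2N}_L\to\cdots\to\Omega^1_L\to\Omega^0_L,
\end{equation}
where $\Omega^p_L$ sits in degree $-p$ and the differential is contraction with
the vector field of $y\in\g$. We are going to prove that
$H^j(\Nt,\Omega^p_L)=0$ for $j>p$.

\paragraph{4.2} Let $e\in\g$ be nilpotent, and let $S=e+\g^f$ be the Slodowy
slice attached to an $\mathfrak{sl}_2$-triple $(e,h_e,f)$. We recall some
standard facts (see \cite{GG}). The map $\Gd\times S\to\g$ is smooth. Hence
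$\widetilde S=\pi^{-1}(S)$ is smooth and transversal to all the strata of
$D_J$, and $\widetilde S\to S$ is projective and semismall. The restriction
$\sigma_S$ of $\sigma$ is symplectic. The Kazhdan action of $\C^*$ contracts
$S$ to $e$, lifts to $\widetilde S$ and preserves $D_J\cap\widetilde S$. We
count weights so that functions on $S$ have weights $\geq0$. Then $\sigma_S$
has positive weight. Put $\dim\widetilde S=2m$ and
$$\Omega^p_{S,L}=\Omega^p_{\widetilde S}(\log(D_J\cap\widetilde S))\otimes L.$$

Let $Y\to\widetilde S$ be the normalized cyclic cover defined by
(\ref{E:root}). It has quotient singularities. We replace $\C^*$ by a finite
cover, so that it acts on $Y$. Let $\widetilde\Omega^p_Y$ be the sheaf of
reflexive $p$-forms. Because $0<a_\alpha<1$, the sheaves $\Omega^p_{S,L}$ and
$\Omega^p_{S,L'}$ are the eigensheaves of the direct image of
$\widetilde\Omega^p_Y$ for two inverse characters of the Galois group. This is
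\cite{EV}, Lemma 3.16; it suffices to check it in codimension one. We give them
the resulting action of $\C^*$, and set
$$A(p)=R\Gamma(\widetilde S,\Omega^p_{S,L}),\qquad
A_e(p)=R\Gamma_{\pi^{-1}(e)}(\widetilde S,\Omega^p_{S,L}).$$

\begin{lem}\hfill
\begin{enumerate}
\item[i)] The cohomology of $A(p)$ lies in degrees $\leq2m-p$ and in weights
$\geq0$. If $p\neq m$, its part of weight zero lies in degrees $<2m-p$.
\item[ii)] The cohomology of $A_e(p)$ lies in degrees $\geq2m-p$ and in weights
$\leq0$. If $p\neq m$, its part of weight zero lies in degrees $>2m-p$.
\end{enumerate}
\end{lem}
\noindent
\textit{Proof.} The Serre dual of $\Omega^p_{S,L}$ is $\Omega^{2m-p}_{S,L'}$.
By Grothendieck duality and local duality, $H^jA_e(p)$ is the graded dual of
$H^{2m-j}(\widetilde S,\Omega^{2m-p}_{S,L'})$. So ii) follows from i) for $L'$,
and it is enough to prove i) for $R\Gamma(Y,\widetilde\Omega^p_Y)$.

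The variety $Y$ is a rational homology manifold. Hence $\mathbb{Q}_Y[2m]$
underlies a pure Hodge module, and the graded pieces of its de Rham complex are
the $\widetilde\Omega^p_Y[2m-p]$. Its direct image on $S$ is perverse by
semismallness, so is a single Hodge module. The graded de Rham complex of a
Hodge module lies in degrees $\leq0$, and its formation commutes with
projective direct image \cite{Sa}. As $S$ is affine, this gives the bound on
degrees.

For the weights we use a compactification, in the manner of \cite{Te}. Let
$E\subset Y$ be the fiber over $e$, and put
$$\overline Y=\big((Y\times\mathbb{A}^1)\setminus(E\times0)\big)/\C^*,$$
where $\C^*$ acts on $\mathbb{A}^1$ by dilations. This variety is projective
over a weighted projective space, and it contains $Y$ as the complement of the
divisor $Y_\infty=(Y\setminus E)/\C^*$. Let $\varphi$ be a function on $S$ of
weight $l>0$, and let $U\subset Y$ be the locus $\varphi=1$. It has quotient
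singularities, and the charts $(U\times\mathbb{A}^1)/\mu_l$ cover $Y_\infty$.
In such a chart $Y_\infty$ is given by the vanishing of the coordinate $z$ of
$\mathbb{A}^1$. The action of $\C^*$ coming from $Y$ is trivial on $U$, and $z$
has weight $-1$. So the reflexive forms on $U\times\C^*$ of weights $\leq0$ are
exactly those which are logarithmic along $z=0$.

It follows that the direct image of $\widetilde\Omega^p_Y$ on $\overline Y$
contains $\widetilde\Omega^p_{\overline Y}(\log Y_\infty)$, and that the
cohomology of the quotient has positive weights. By \cite{St}, Section 1,
$$H^j\big(\overline Y,\widetilde\Omega^p_{\overline Y}(\log Y_\infty)\big)
=\mathrm{gr}_F^p\,H^{p+j}(Y,\C),$$
and the connected group $\C^*$ acts trivially on this space. Therefore
$H^j(Y,\widetilde\Omega^p_Y)$ has weights $\geq0$, and its part of weight zero
is $\mathrm{gr}_F^pH^{p+j}(Y,\C)$. Finally $H^{2m}(Y,\C)=H^{2m}(E,\C)$ is of
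Hodge type $(m,m)$, since $\dim E\leq m$.\qed

\paragraph{4.3} The lemma has the following consequence.

\begin{prop} For all $j$ and all $p\leq N$, multiplication by $\sigma^{N-p}$ is
an isomorphism $R^j\pi_*\Omega^p_L\to R^j\pi_*\Omega^{2N-p}_L$.
\end{prop}
\noindent
\textit{Proof.} Consider a graded sheaf $\bigoplus_p\mathcal{F}^p$ with an
operator $\sigma$ of degree two. Call it \emph{Lefschetz} with center $c$ if
$\sigma^{l}:\mathcal{F}^{c-l}\to\mathcal{F}^{c+l}$ is an isomorphism for all
$l\geq0$. This means that $\sigma$ extends to an action of $\mathfrak{sl}_2$
compatible with the grading. So the property passes to tensor products and to
direct summands. We must show that
$\mathcal{A}^j=\bigoplus_pR^j\pi_*\Omega^p_L$ is Lefschetz with center $N$ at
each nilpotent $e$. By equivariance and descending induction on orbits, we may
assume that this holds at all points of $S\setminus\{e\}$.

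We first pass to the slice. Put
$\mathcal{A}^j_S=\bigoplus_pR^j\pi_*\Omega^p_{S,L}$ and $\mathfrak{w}=[f,\g]$.
The subvariety $\widetilde S$ is cut out by the functions
$\langle x-e,\xi\rangle$, $\xi\in\mathfrak{w}$. Their Hamiltonian fields are
those of the action of $\mathfrak{w}$, and are tangent to $D_J$. Along
$\widetilde S$ we thus have a decomposition
$$T_{\Nt}(-\log D_J)|_{\widetilde S}
=T_{\widetilde S}(-\log(D_J\cap\widetilde S))\oplus\mathfrak{w},$$
which is orthogonal for $\sigma$. On $\mathfrak{w}$ the form $\sigma$ is
$\pm\langle x,[\xi,\eta]\rangle$. It is nondegenerate and is pulled back from
$S$. By base change along $\Gd\times S\to\g$,
$$\mathcal{A}^j|_S=\mathcal{A}^j_S\otimes_{\OO_S}
(\Lambda\mathfrak{w}^*\otimes\OO_S),$$
and $\mathcal{A}^j$ is Lefschetz at a point of $S$ if and only if this
restriction is. The second factor is Lefschetz with center $N-m$. It has a
direct summand concentrated in the middle degree, namely the nonzero vector
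bundle of primitive forms. Hence $\mathcal{A}^j$ is Lefschetz at a point of $S$
if and only if $\mathcal{A}^j_S$ is Lefschetz with center $m$ at that point.

Fix $p<m$, and let $g>0$ be the weight of $\sigma_S^{m-p}$. The cone of
$$\sigma_S^{m-p}:R\pi_*\Omega^p_{S,L}\to R\pi_*\Omega^{2m-p}_{S,L}$$
is supported at $e$, so its cohomology and its local cohomology agree. For each
weight $k$ of the source, we get two descriptions of one complex:
\begin{align}
C_k&=\mathrm{Cone}\big(A(p)_k\to A(2m-p)_{k+g}\big),\tag{a}\\
C_k&=\mathrm{Cone}\big(A_e(p)_k\to A_e(2m-p)_{k+g}\big).\tag{b}
\end{align}
We show that $C_k=0$, using Lemma 4.2 and the inequality $p<2m-p-1$.
\begin{itemize}
\item If $k>0$ both terms of (b) vanish. If $k<-g$ both terms of (a) vanish.
\item If $-g<k<0$ then $C_k=A(2m-p)_{k+g}$ by (a), which lies in degrees
$\leq p$. By (b), $C_k=A_e(p)_k[1]$ lies in degrees $\geq2m-p-1$.
\item If $k=0$ then $C_k$ lies in degrees $\leq2m-p-1$ by (a). By (b),
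$C_k=A_e(p)_0[1]$ lies in degrees $\geq2m-p$.
\item If $k=-g$ then $C_k=A(2m-p)_0$ by (a), which lies in degrees $<p$. By
(b), $C_k$ lies in degrees $\geq p$.
\end{itemize}
So the cone vanishes, and $\mathcal{A}^j_S$ is Lefschetz at $e$ for all
$j$.\qed

\paragraph{4.4}\textit{Proof of Theorem 2.3.} Lemma 4.2 for $e=0$ says that
$H^j(\Nt,\Omega^p_L)=0$ for $j>2N-p$. With Proposition 4.3 this gives
$$H^j(\Nt,\Omega^p_L)=0\qquad\text{for }j>\min(p,2N-p).$$
By (\ref{E:koszul}), $\mathbf{R}_\tau$ lies in degrees $\leq0$. So does the
complex $\mathbf{R}'$ defined in the same way from $L'$.

Both are bounded complexes with finitely generated cohomology over
$\C[\g\times\g]$. They are supported on the commuting pairs with $x$ nilpotent.
This locus has dimension $\dim\g$, as there are finitely many nilpotent orbits.
The complexes (\ref{E:koszul}) for $L$ and for $L'$ are exchanged by the
functor $R\mathcal{H}om(\,\cdot\,,\omega_{\Nt}[2N])$. Grothendieck duality for
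the projective map $\Nt\times\g\to\g\times\g$ then gives
$$\mathbf{R}_\tau\simeq
\RHom_{\C[\g\times\g]}\big(\mathbf{R}',\C[\g\times\g]\big)[\dim\g].$$
The right side lies in degrees $\geq0$, because $\mathbf{R}'$ lies in degrees
$\leq0$ and its support has codimension at least $\dim\g$. So $\mathbf{R}_\tau$
is concentrated in degree zero, and by symmetry so is $\mathbf{R}'$. A module
whose dual is concentrated in one degree is Cohen-Macaulay.\qed

\section{Local cohomology of central sheaves}

\paragraph{5.1} Conjugation by an invertible object of $D$ preserves
$Z_\lambda$. By Proposition 3.2 and Section 1.1,
$$\Hom(Z_\lambda,\delta_\tau[n])\simeq
\Hom(Z_\lambda*j_{s_k*}*\cdots*j_{s_1*},J_\mu[n]),$$
both in $D$ and in $D'$. Form the derived fiber product
$$\ZZ=\ZZ_{\alpha_k}\times_{\Nt}\cdots\times_{\Nt}\ZZ_{\alpha_1},$$
with $\ZZ=\Delta$ if $J=\emptyset$. Composition of correspondences maps $\ZZ$
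to $\St$. This map is a closed immersion, because the Bott-Samelson map of a
word with distinct letters is one. The diagonal $\Delta$ lifts to $\ZZ$. By
Theorem 1.4, the two $\Hom$ spaces above are the cohomology groups of
$$\mathbf{E}=\RHom^{\Gd}_{\St}(V_\lambda\otimes\OO_\ZZ,\OO_\Delta(\mu)),\qquad
\mathbf{E}'=\RHom^{\Gd}_{\St'}(V_\lambda\otimes\OO_\ZZ,\OO_\Delta(\mu)).$$
These complexes are graded by the dilations of $\g$. We normalize this
\emph{internal degree} so that linear functions of $x$ have degree one.

\paragraph{5.2} Below, $\mathbb{T}$ denotes a tangent complex restricted to
$\Delta$.

\begin{lem} We have $\mathbb{T}_{\ZZ/\St}\simeq\PP[-2]$, where $\n_J^*$ has
internal degree $0$ and $\bb_J^*$ has internal degree $-1$. Moreover
$\mathbb{T}_{\ZZ/\St'}\simeq\mathrm{Cone}(\ft^*\to\PP)[-2]$, where
$\ft^*\to\bb_J^*$ is dual to the projection $\bb_J\to\ft$.
\end{lem}
\noindent
\textit{Proof.} The derived scheme $\St$ is the zero locus in $\BB\times\Nt$ of
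the section $x\bmod\n'$ of $\g/\n'$, where $\n'$ is the nilradical attached to
the point of $\BB$. So
$$\mathbb{T}_{\St/\Nt}=[\,\g/\bb\to\g/\n\,],\qquad\xi\mapsto[\xi,x],$$
in degrees $0$ and $1$. The two terms have internal degrees $0$ and $-1$.

Near $\Delta$, the divisor $\ZZ_\alpha\subset Y_\alpha$ has equation
$zx_\alpha=0$, where $z$ is a coordinate on the fibers of $Y_\alpha$ vanishing
on $\Delta$. So $\mathbb{T}_{\ZZ_\alpha/\Nt}=[\,\g_\alpha\to\OO\,]$, with
differential $x_\alpha$. On $Y_\alpha$ the section $x\bmod\n'$ is divisible by
the equation of $\ZZ_\alpha$. Hence the map to $\mathbb{T}_{\St/\Nt}$ is given
by a map of two-term complexes. In degree $0$ it is the inclusion
$\g_\alpha\subset\g/\bb$. In degree $1$ it is determined by the differentials.
Since $[e_\alpha,x]\equiv x_\alpha\alpha^\vee$ modulo $\n$ for a suitable root
vector $e_\alpha$, it is the inclusion of the line
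$\C\alpha^\vee\subset\bb/\n$.

There are maps $\ZZ_\alpha\to\ZZ$ over $\St$, which put the diagonal in all the
other factors. They split the filtration of $\mathbb{T}_{\ZZ/\Nt}$ obtained by
forgetting the factors one at a time. So $\mathbb{T}_{\ZZ/\Nt}$ is the direct
sum of the $\mathbb{T}_{\ZZ_\alpha/\Nt}$. This sum embeds termwise in
$\mathbb{T}_{\St/\Nt}$, with quotient
$$\Big[\;\g\Big/\Big(\bb+\sum_{\alpha\in J}\g_\alpha\Big)\longrightarrow
\g\Big/\Big(\n+\sum_{\alpha\in J}\C\alpha^\vee\Big)\;\Big].$$
The invariant form identifies the quotient with $\PP[-1]$, which proves the
first assertion. For the second, replace $\g/\n'$ by $\g/\bb'$. This has the
effect of dividing the term $\g/\n$ by $\bb/\n=\ft\simeq\ft^*$.\qed

\paragraph{5.3} Let $\TT$ and $\TT'$ be the structure sheaves of the derived
schemes $\Delta\times_{\St}\ZZ$ and $\Delta\times_{\St'}\ZZ$. They are
augmented commutative dg algebras over $\OO_{\Nt}$, in degrees $\leq0$, with
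$H^0=\OO_{\Nt}$. By adjunction,
$$\mathbf{E}=\RHom^{\Gd}_{\Nt}(V_\lambda\otimes\TT,L),\qquad
\mathbf{E}'=\RHom^{\Gd}_{\Nt}(V_\lambda\otimes\TT',L).$$
In characteristic zero such an algebra carries Quillen's filtration $F^b$ by
the derived powers of the augmentation ideal \cite{Q}. This filtration is
functorial, $F^b$ lies in degrees $\leq-b$, and $F^b/F^{b+1}$ is the $b$th
symmetric power of the cotangent complex at the augmentation. Here these
cotangent complexes are dual to $\mathbb{T}_{\ZZ/\St}$ and
$\mathbb{T}_{\ZZ/\St'}$. We obtain filtrations of $\mathbf{E}$ and
$\mathbf{E}'$, compatible with the internal degree. They are finite in each
cohomological degree, since $\RHom(F^b,L)$ lies in degrees $\geq b$.

By Lemma 5.2 and Theorem 2.3,
$$\mathrm{gr}_b\,\mathbf{E}
=\Hom_{\Gd}\big(V_\lambda,R\Gamma(\Nt,\Sym^b\PP\otimes L)\big)[-2b]
=\bigoplus_a(M_\lambda)_{a,b}[-2b].$$
All these pieces lie in even degrees. Therefore
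\begin{equation}\label{E:even}
H^{2b+1}\mathbf{E}=0,\qquad H^{2b}\mathbf{E}=\bigoplus_a(M_\lambda)_{a,b},
\end{equation}
and $(M_\lambda)_{a,b}$ has internal degree $a-b$.

The symmetric algebra of $\mathrm{Cone}(\ft^*\to\PP)$ is
$\Sym\,\PP\otimes^L_{\C[\ft]}\C$. So in the same way
\begin{equation}\label{E:tor}
H^{2b-p}\,\mathrm{gr}_b\,\mathbf{E}'
=\bigoplus_a\Tor_p^{\C[\ft]}(M_\lambda,\C)_{a,b},
\end{equation}
again with internal degree $a-b$.

\paragraph{5.4}\textit{Proof of Theorem 2.4.} In view of (\ref{E:dual}),
(\ref{E:dual2}), (\ref{E:even}) and (\ref{E:tor}), it remains to find the
eigenvalues of Frobenius and to prove the two cases of degeneration.

\paragraph{}\textit{Eigenvalues.} By Theorem 1.4 iii), Frobenius acts on
$H^*\mathbf{E}$ and $H^*\mathbf{E}'$ as the dilation by $q^{\pm1}$, composed
with an automorphism of $V_\lambda\otimes\OO_\ZZ$ and an automorphism of
$\OO_\Delta(\mu)$. The second automorphism is a scalar. Since $\OO_\ZZ$ is
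invertible, the first belongs to
$$\mathrm{End}(Z_\lambda)
=\big(\mathrm{End}(V_\lambda)\otimes\C[\Nt]\big)^{\Gd}.$$
This is a finite-dimensional graded algebra equal to $\C$ in degree zero.
Filtering by the powers of its radical, we see that the first automorphism also
changes the eigenvalues only by a scalar. Hence there is a constant $\kappa$
such that the part of internal degree $a-b$ accounts for the eigenvalue
$\kappa q^{\pm(b-a)}$ on $H^*_I(i^!Z_\lambda)$.

For $\lambda=0$, the space $H^2_I(\mathrm{pt})$ has bidegree $(0,1)$ and
eigenvalue $q$. So the sign is $+$. The Hilbert series of $H^0\mathbf{E}$ is
$K_\lambda(t_1,0)$, which has degree $h$. Lemma 1.2 now gives
$\kappa q^{-h}=1$. The same argument applies to $\mathbf{E}'$, because
$H^0\mathbf{E}'=H^0\mathbf{E}$ as graded spaces.

\paragraph{}\textit{The case $J=\emptyset$.} Here $\ZZ=\Delta$, and
$\Delta\times_{\St'}\Delta$ is the loop group of the pointed $\Nt$-scheme
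$\St'$. Squaring in this group is an endomorphism of the augmented algebra
$\TT'$, and it acts by $2$ on the cotangent complex. It therefore acts on the
spectral sequence, by $2^b$ on $\mathrm{gr}_b$. Every differential changes $b$,
and so vanishes.

\paragraph{}\textit{The case $J=\Sigma$.} Let $\mathfrak{z}$ be the center of
$\g$. Then $\bb_J=\mathfrak{z}\oplus\n$, so
$M_\lambda=M^0\otimes\C[\mathfrak{z}]$, where $M^0$ has Hilbert series
$K_\lambda$. Hence
$\Tor^{\C[\ft]}(M_\lambda,\C)=M^0\otimes\Lambda(\ft/\mathfrak{z})^*$. Let $u$
record the degree and $v$ the exponent of the eigenvalue. The first term of the
spectral sequence then has Poincar\'e polynomial
\begin{equation}\label{E:poinc}
v^h(1+uv)^{|\Sigma|}K_\lambda(v^{-1},u^2v).
\end{equation}
We check that $H^*(i^!Z_\lambda)$ has the same polynomial.

A class $\xi\in H^2_T(\mathrm{pt})=\Hom_D(\delta_1,\delta_1[2])$ acts on any
object of $D$ by left and by right convolution. The two actions agree on
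$Z_\lambda$, since they agree on $V_\lambda\otimes\OO_\Delta$. The left action
is multiplication by $\xi$. The right action is multiplication by an
equivariant Chern class on $\Fl$, whose restriction to the point $\tau$ is
$\bar\tau\xi$. So $\xi-\bar\tau\xi$ acts by zero on the equivariant complex
$i^!Z_\lambda$, and hence on its $T'$-equivariant cohomology for every subtorus
$T'\subset T$.

By Section 3.2, $\bar\tau$ is conjugate to a Coxeter element of $W$. The
classes $\xi-\bar\tau\xi$ are therefore all the classes which vanish on the
connected center $T_0$ of $G$. Descend from $T$ to $T_0$ by a chain of
$|\Sigma|$ subtori of successive codimension one. At each step the Euler class
acts by zero, so the Gysin sequence multiplies the Poincar\'e series by $1+uv$.
The torus $T_0$ has dimension $r$ and acts trivially on $\Fl$, so
$H^*_{T_0}(i^!Z_\lambda)=H^*(i^!Z_\lambda)\otimes H^*_{T_0}(\mathrm{pt})$.
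Starting from the series $v^hK_\lambda(v^{-1},u^2v)/(1-u^2v)^r$ of part i), we
arrive at (\ref{E:poinc}).\qed

\paragraph{5.5}\textit{Proof of Corollary 2.5.} The polynomial $K_\lambda$ is
the Hilbert series of $M^0$, so its coefficients are nonnegative. By
(\ref{E:dual2}), the polynomial of the stalk is obtained from (\ref{E:poinc})
by inverting $u$ and $v$ and multiplying by $(uv)^d$. Since $d=2h+n-1$, this is
the stated formula.\qed

\small
\begin{thebibliography}{BHMPS}

\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, \emph{Perverse sheaves on
affine flags and Langlands dual group}, Israel J. Math. \textbf{170} (2009).

\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, \emph{Coherent
Springer theory and the categorical Deligne-Langlands correspondence}, Invent.
Math. \textbf{235} (2024).

\bibitem[B]{B} R. Bezrukavnikov, \emph{On two geometric realizations of an
affine Hecke algebra}, Publ. Math. IH\'ES \textbf{123} (2016), 1--67;
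corrected version arXiv:1209.0403.

\bibitem[BR]{BR} R. Bezrukavnikov, S. Riche, \emph{Affine braid group actions
on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{45} (2012).

\bibitem[BHMPS]{BHMPS} J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger,
\emph{A shuffle theorem for paths under any line}, Forum Math. Pi \textbf{11}
(2023).

\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems},
DMV Seminar \textbf{20}, Birkh\"auser (1992).

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Construction of central elements in the
affine Hecke algebra via nearby cycles}, Invent. Math. \textbf{144} (2001).

\bibitem[GL]{GL} P. Galashin, T. Lam, \emph{Positroids, knots, and
$q,t$-Catalan numbers}, Duke Math. J. \textbf{173} (2024).

\bibitem[GG]{GG} W. L. Gan, V. Ginzburg, \emph{Quantization of Slodowy slices},
Int. Math. Res. Not. (2002).

\bibitem[Gi]{Gi} V. Ginzburg, \emph{Isospectral commuting variety, the
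Harish-Chandra $\mathcal{D}$-module, and principal nilpotent pairs}, Duke Math.
J. \textbf{161} (2012).

\bibitem[GN]{GN} E. Gorsky, A. Negu\c{t}, \emph{The trace of the affine Hecke
category}, Proc. London Math. Soc. \textbf{126} (2023).

\bibitem[Go]{Go} U. G\"ortz, \emph{Alcove walks and nearby cycles on affine
flag manifolds}, J. Algebraic Combin. \textbf{26} (2007).

\bibitem[GH]{GH} U. G\"ortz, T. Haines, \emph{The Jordan-H\"older series for
nearby cycles on some Shimura varieties and affine flag varieties}, J. Reine
Angew. Math. \textbf{609} (2007).

\bibitem[H]{H} T. Haines, \emph{Test functions for Shimura varieties: the
Drinfeld case}, Duke Math. J. \textbf{106} (2001).

\bibitem[HL]{HL} X. He, T. Lam, \emph{Projected Richardson varieties and affine
Schubert varieties}, Ann. Inst. Fourier \textbf{65} (2015).

\bibitem[L]{L} G. Lusztig, \emph{Singularities, character formulas, and a
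$q$-analog of weight multiplicities}, Ast\'erisque \textbf{101--102} (1983).

\bibitem[Ma]{Ma} X. Ma, \emph{From Cherednik algebras to torus knot homology
via cuspidal $D$-modules}, arXiv:2407.00971.

\bibitem[Me]{Me} A. Mellit, \emph{Toric braids and $(m,n)$-parking functions},
Duke Math. J. \textbf{170} (2021).

\bibitem[Q]{Q} D. Quillen, \emph{On the (co-)homology of commutative rings},
Proc. Sympos. Pure Math. \textbf{17} (1970).

\bibitem[Sa]{Sa} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS
\textbf{24} (1988); \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990).

\bibitem[S]{S} O. Schiffmann, \emph{On the center of affine Hecke algebras of
type A}, arXiv:math/0005182.

\bibitem[St]{St} J. Steenbrink, \emph{Mixed Hodge structure on the vanishing
cohomology}, in Real and complex singularities (Oslo, 1976), Sijthoff and
Noordhoff (1977).

\bibitem[Te]{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann.
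of Math. \textbf{152} (2000).

\bibitem[Ti]{Ti} B. Tighe, \emph{Symmetries and vanishing theorems for
symplectic varieties}, arXiv:2410.07515.

\bibitem[X]{X} Z. Xin, \emph{Perverse-Hodge complexes for Lagrangian fibrations
and symplectic resolutions}, arXiv:2503.14890.

\end{thebibliography}

\end{document}
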